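\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{The}{Theorem}[subsection]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Rem}[The]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\step}[2]{\par\bigskip\noindent$\bullet$ {\bf #1 step}: {\it #2}\par\medskip}
\newenvironment{proof}{\par\noindent{\it Proof.}}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\large\bf A Classification of Stable Integral Varifolds in\\ Complex, Quaternionic and Cayley Projective Spaces}
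\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{2ex}

\noindent{\bf Abstract.} {\small Lawson and Simons showed that stable integral cycles in $\C\PP^n$ are algebraic. For varifolds, for cycles modulo $\nu$, and in $\HH\PP^n$ or the Cayley plane, their method determines the tangent planes almost everywhere. We complete the classification, with no hypothesis on the singular set. A stable integral varifold is a finite sum of algebraic varieties in $\C\PP^n$, and a finite sum of projective subspaces in $\HH\PP^n$ or $\OO\PP^2$. The proof rests on a version of King's structure theorem in which stationarity replaces closedness, and which holds over $\C$, $\HH$ and $\OO$. In $\C\PP^n$ we go further: we characterize all stable varifolds, rectifiable or not, and prove that the upper level sets of their densities are algebraic, although the associated currents need not be closed.}

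\subsection{Introduction}

Let $\K$ be one of the algebras $\C$, $\HH$, $\OO$, and let $M=\K\PP^n$, where $n\geq2$, and $n=2$ if $\K=\OO$. We give $M$ its symmetric metric, with sectional curvatures ranging over $[1,4]$. By a {\it variety} in $M$ we mean an irreducible complex algebraic subvariety if $\K=\C$, and a projective subspace over $\K$ if $\K=\HH$ or $\OO$. By Wirtinger's inequality and its analogues ([Ber72]), a variety minimizes volume in its homology class.

An {\it $m$-varifold} $V$ is a Radon measure on the bundle of unoriented tangent $m$-planes $P$. Its projection to $M$ is the weight $\|V\|$. A countably $m$-rectifiable set with an integrable multiplicity $\theta>0$ defines a {\it rectifiable} varifold, which is {\it integral} if $\theta$ takes integer values. We write $|A|$ for the varifold of a set $A$ with multiplicity one. For a smooth vector field $X$ with flow $\varphi_t$, put
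\[
\delta V(X)=\frac{d}{dt}\Big|_{t=0}\int\Jac_P\varphi_t\,dV,\qquad
Q(X)=\frac{d^2}{dt^2}\Big|_{t=0}\int\Jac_P\varphi_t\,dV .
\]
Then $\delta V(X)=\int\operatorname{div}_PX\,dV$, and $Q$ is a quadratic form. The varifold is {\it stationary} if $\delta V=0$, and {\it stable} if in addition $Q\geq0$. Both conditions pass to positive combinations, so we have a supply of examples.

\medskip
\noindent{\bf Remark.} {\it If the $A_j$ are varieties of real dimension $m$, if $c_j>0$, and if $\sum c_j|A_j|$ has finite mass, then $\sum c_j|A_j|$ is a stable varifold.}
\medskip

This paper is devoted to the converse. Throughout, $m$ is positive and smaller than the ambient dimension.

\begin{The}\label{main}
Let $V$ be a stable integral $m$-varifold in $\C\PP^n$, $\HH\PP^n$ or $\OO\PP^2$, or more generally a stable rectifiable $m$-varifold whose multiplicity is bounded below by a positive constant. Then $V$ is a finite sum $\sum c_j|A_j|$, where the $A_j$ are varieties of real dimension $m$ and the $c_j$ are positive constants.
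\end{The}

A rectifiable cycle is called stable when its varifold is. The constancy theorem for cycles then gives the following.

\begin{Cor}\label{cycles}
In these spaces, the stable rectifiable cycles with coefficients in $G=\mathbb Z$ or $G=\mathbb Z/\nu$ are exactly the finite sums $\sum g_j[A_j]$, with $g_j\in G$ and $A_j$ varieties.
\end{Cor}

In $\C\PP^n$, with K\"ahler form $\omega$, we need neither rectifiability nor a bound on the multiplicity. Call a $2p$-varifold {\it complex} if almost all its planes are complex. Giving each plane its complex orientation $\vec P$, we obtain a positive current of bidimension $(p,p)$,
\[
T_V(\phi)=\int\langle\phi,\vec P\rangle\,dV .
\]
We denote by $\Theta$ the $m$-dimensional density of $\|V\|$, and by $\Hm^m$ the Hausdorff measure.

\begin{The}\label{cpn}
Let $V\neq0$ be an arbitrary $m$-varifold in $\C\PP^n$.

\smallskip
1) $V$ is stable if and only if $m=2p$, $V$ is complex, and the current $T_V\wedge\omega^{\max(p-2,0)}$ is closed.

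\smallskip
2) If $V$ is stable, then $\{\Theta\geq c\}$ is an algebraic set of dimension $\leq p$ for every $c>0$. There are at most countably many $p$-dimensional varieties $A_j$ and constants $c_j>0$ such that
\[
\|V\|=\sum c_j\,\Hm^m|_{A_j}+\mu,
\]
where the measure $\mu\geq0$ vanishes on all sets of finite $\Hm^m$ measure.

\smallskip
3) If $V$ is stable and rectifiable, then $V=\sum c_j|A_j|$.
\end{The}

The classification problem goes back to Lawson and Simons [LS73]. They showed that round spheres carry no stable varifolds of intermediate dimension, so Theorem \ref{main} finishes the classification of stable integral varifolds in the simply connected compact symmetric spaces of rank one. In $\C\PP^n$ they showed that stability forces the tangent planes to be complex, and deduced that stable integral cycles are algebraic. That deduction uses the structure theorem for {\it closed} rectifiable currents of bidimension $(p,p)$ with integer coefficients. This theorem is due to King [Kin71] for positive currents and to Harvey and Shiffman [HS74] in general, a hypothesis on the support being removed in [Shi86] and [Ale97]. It does not apply to a varifold or to a cycle modulo $\nu$ when $p\geq2$, because stationarity only says that $T_V\wedge\omega^{p-1}$ is closed. Indeed, $T_V$ can fail to be closed for a stable varifold (Remark \ref{notclosed}).

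The spaces $\HH\PP^n$ and $\OO\PP^2$ were studied by Ohnita [Ohn86] and by Howard and Wei [HW15]; see also [LL10]. These works classify the smooth stable submanifolds and determine the tangent planes of stable currents. As far as we know, no classification free of assumptions on the singular set was available there, even for integral currents. The recent preprint [Ope26] bounds by $m-1$ the dimension of the singular set of a stationary integral $m$-varifold in Euclidean space. Such a bound still allows sheets to meet along a common boundary, and we do not use it. We deduce Theorem \ref{main} from a local result which contains King's theorem.

A {\it $\K$-plane} in $\K^n$ is a right $\K$-linear subspace if $\K=\C$ or $\HH$. In $\OO^2$ it is one of the lines $\{y=ax\}$, $a\in\OO$, or $\{x=0\}$. In an affine chart of $\K\PP^n$, the proper projective subspaces of positive dimension are the translates of the $\K$-planes of that dimension.

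\begin{The}\label{local}
Let $\Omega\subset\K^n$ be an open set with any smooth Riemannian metric. Let $V$ be a stationary rectifiable $m$-varifold in $\Omega$ whose multiplicity is bounded below by a positive constant and whose tangent planes are almost all $\K$-planes. Then $V$ is locally a finite sum $\sum c_j|A_j|$ with constants $c_j>0$. The $A_j$ are irreducible complex analytic sets if $\K=\C$, and translates of $\K$-planes if $\K=\HH$ or $\OO$.
\end{The}

Both proofs turn an almost everywhere condition on tangent planes into a subharmonic function. For Theorem \ref{local} we slice the support by parallel planes and show that the logarithm of the largest Vandermonde product of a slice is subharmonic. For Theorem \ref{cpn} we show that a potential of the weight is subharmonic on each complex line, up to a smooth error.

We do not know whether the lower bound on the multiplicity can be dropped in Theorem \ref{local}, or in Theorem \ref{main} for $\K\neq\C$. The analogue of Theorem \ref{main} for $\K=\R$ is false (Remark \ref{real}).

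\subsection{Preliminaries}

We use the following facts from [All72] and [Sim83]. If $V$ is stationary for a smooth metric, its density $\Theta$ exists everywhere, is finite, and is upper semicontinuous. For a Borel set $E$ and $c>0$,
\begin{equation}\label{dens}
\begin{split}
\Theta\geq c\text{ on }E\ &\Longrightarrow\ c\,\Hm^m(E)\leq\|V\|(E),\\
\Theta\leq c\text{ on }E\ &\Longrightarrow\ \|V\|(E)\leq2^mc\,\Hm^m(E).
\end{split}
\end{equation}
Suppose also that $V$ is rectifiable with multiplicity $\geq\theta_0>0$, and let $Z$ be the support of $\|V\|$. Then $\Theta\geq\theta_0$ on $Z$ and $\|V\|=\Theta\,\Hm^m|_Z$. So $Z$ has locally finite $\Hm^m$ measure, and every subset of full measure is dense in $Z$.

Two deeper theorems will be needed. The first is due to Menne [Men13] for integral varifolds and to Santilli [San21] as stated.

\medskip
\noindent{\bf Theorem (Menne, Santilli).} {\it The support of a rectifiable $m$-varifold in a Euclidean open set, with bounded generalized mean curvature and density bounded below by a positive constant, is covered up to an $\Hm^m$-null set by countably many $m$-dimensional submanifolds of class $C^2$.}
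\medskip

The conclusion holds for the set $Z$ above. Indeed, a local isometric embedding of the ambient manifold in a Euclidean space turns $V$ into a varifold of bounded mean curvature. The resulting submanifolds are tangent to the ambient manifold at almost all their points in $Z$, and near these points the normal retraction maps them onto $C^2$ submanifolds of it.

\medskip
\noindent{\bf Theorem (Siu [Siu74]).} {\it If $u$ is plurisubharmonic and $c>0$, the set of points where the Lelong number of $u$ is at least $c$ is analytic.}
\medskip

The next lemma is known ([LS73], [Ohn86], [HW15]). We recall its proof to make clear that it is pointwise, and so applies to all varifolds. Embed $M$ isometrically in the Euclidean space of Hermitian matrices over $\K$, with a suitably scaled trace form, as the set of projectors of trace one. Let $f_1,\dots,f_L$ be the restrictions of orthonormal linear coordinates, and let $Y_l=\nabla f_l$.

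\begin{Lem}\label{trace}
If $V$ is a stable varifold in $M$, then $Q(Y_l)=0$ for all $l$, and in any affine chart almost all planes of $V$ are $\K$-planes.
\end{Lem}

\begin{proof}
Let $(e_i)$ and $(e_\alpha)$ be orthonormal bases of $P$ and $P^\perp$. Let $\II$ be the second fundamental form of $M$, and $\kappa$ the sectional curvature. For the flows $\varphi^l_t$ of the $Y_l$, the trace formula of [LS73] reads
\[
\sum_l\frac{d^2}{dt^2}\Big|_{t=0}\Jac_P\varphi^l_t
=\sum_{i,\alpha}\big(|\II(e_i,e_\alpha)|^2-\kappa(e_i,e_\alpha)\big).
\]
The geodesics of $M$ are round circles of length $\pi$, so $|\II(v,v)|^2=4|v|^4$. Polarization and the Gauss equation give $3|\II(v,w)|^2=4-\kappa(v,w)$ for orthonormal $v,w$. Hence
\begin{equation}\label{tracef}
\sum_lQ(Y_l)=-\frac43\int\sum_{i,\alpha}\big(\kappa(e_i,e_\alpha)-1\big)\,dV\leq0 .
\end{equation}
By stability, each $Q(Y_l)$ vanishes, and for almost every $P$ we have $\kappa(v,w)=1$ for all unit vectors $v\in P$, $w\in P^\perp$. This equality means that $w$ is orthogonal to the projective line tangent to $v$. So $P$ contains the tangent space of that line for each $v\in P\setminus\{0\}$, and is a $\K$-plane. For $\K=\OO$ we use here that two distinct lines span $\OO^2$.
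\end{proof}

We call a map $\K^p\to\K^q$ {\it $\K$-linear} if its graph is a $\K$-plane. For $\K=\OO$ this means $p=q=1$ and $x\mapsto ax$. These maps form a real vector space. A $C^2$ map from a ball of $\K^p$ to $\K^q$ is {\it regular} if its differential is $\K$-linear at each point. Laplacians and norms on $\K^p$ and $\K^q$ are always Euclidean.

\begin{Lem}\label{regular}
A regular map $u$ is holomorphic if $\K=\C$, and affine if $\K=\HH$ or $\OO$. In each case $u$ is harmonic, and $\log(|u|^2+\varepsilon)$ is subharmonic for all $\varepsilon>0$.
\end{Lem}

\begin{proof}
The second differential $S$ at a point is symmetric and $\K$-linear in each variable. If $\K=\HH$, then $S(v,w)ij=S(vi,wj)=S(v,w)ji$, so $S=0$. If $\K=\OO$ and $a=S(1,1)$, then $S(v,w)=(av)w=(aw)v$. For orthonormal imaginary $v,w$, alternativity gives $(av)w=-(aw)v$. So $a=0$ and $S=0$.

The singular values of a $\K$-linear map have multiplicity at least $2$. Therefore $2|(du)^{t}u|^2\leq|du|^2|u|^2$, where $|du|$ is the Hilbert--Schmidt norm, and
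\[
\Delta\log(|u|^2+\varepsilon)=\frac{2|du|^2}{|u|^2+\varepsilon}-\frac{4|(du)^tu|^2}{(|u|^2+\varepsilon)^2}\geq0 .
\]
\end{proof}

We shall apply the maximum principle on a set about which we have information only almost everywhere. The following lemma moves a maximum away from a given null set. It is a variant of Jensen's lemma on semiconvex functions, and is close to the Lusin property of normal bundles proved in [San19].

\begin{Lem}\label{contact}
Let $W$ be a stationary $\ell$-varifold in an open set $O\subset\R^e$ with a smooth metric. Let $\Gamma$ be the support of $\|W\|$, and let $E$ be an $\Hm^\ell$-null set. Suppose that $C\subset O$ is compact, that $f$ is smooth on $O$, and that
\[
\max_{\Gamma\cap C}f>\max_{\Gamma\cap\partial C}f .
\]
Then, for almost every sufficiently small $a\in\R^e$, the function $f_a(z)=f(z)+a\cdot z$ attains its maximum over $\Gamma\cap C$ at an interior point of $C$ which is not in $E$.
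\end{Lem}

Here and below, the maximum over the empty set is $-\infty$.

\medskip
\begin{proof}
We first recall a maximum principle (compare [Whi16]):

\smallskip
\noindent$(\star)$ {\it If a smooth function $\phi$ has a local maximum on $\Gamma$ at $z_0$, then $\tr_P\Hess\phi(z_0)\leq0$ for some $\ell$-plane $P$.}
\smallskip

\noindent Suppose not. After subtracting $|z-z_0|^4$, the maximum is strict, and $\tr_P\Hess\phi>0$ for all $P$ on a small ball $U$ around $z_0$. Choose a smooth nondecreasing $\lambda\geq0$ such that $\lambda(\phi)$ is positive at $z_0$ and vanishes near $\Gamma\cap\partial U$. The field $X=\lambda(\phi)\nabla\phi$ can be cut off to have compact support in $U$ without being changed near $\Gamma\cap U$. There
\[
\operatorname{div}_PX=\lambda'(\phi)|\nabla^P\phi|^2+\lambda(\phi)\tr_P\Hess\phi,
\]
so $\delta W(X)>0$. This contradiction proves $(\star)$.

The function $\gamma(a)=\max_{\Gamma\cap C}f_a$ is convex, and each maximum point of $f_a$ is a subgradient of $\gamma$ at $a$. For small $a$ these points are interior to $C$. By Alexandrov's theorem, $\gamma$ has a second order Taylor expansion at almost every $a$. Fix such a small $a$. The maximum point is then $z_0=\nabla\gamma(a)$.

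We claim that $D^2\gamma(a)$ has rank at least $\ell$. Let $N$ be its kernel, and $\Pi$ the Euclidean orthogonal projection on $N$. For $z\in\Gamma\cap C$ and $b\in N$,
\[
f_a(z)+b\cdot z\leq\gamma(a+b)=f_a(z_0)+b\cdot z_0+o(|b|^2).
\]
Taking $b=2t\,\Pi(z-z_0)$, we see that $f_a+t|\Pi(z-z_0)|^2$ has a local maximum on $\Gamma$ at $z_0$, for every $t>0$. If the rank were less than $\ell$, every $\ell$-plane $P$ would meet $N$ in a nonzero vector. Then $\tr_P\Hess|\Pi(z-z_0)|^2$ would be positive at $z_0$, uniformly in $P$ by compactness. This contradicts $(\star)$ for large $t$.

The map $\nabla\gamma$ is approximately differentiable almost everywhere, with differential $D^2\gamma$. So almost all of $\R^e$ is covered by countably many sets on each of which $\nabla\gamma=\zeta$ and $D^2\gamma=d\zeta$ for some $C^1$ map $\zeta$ ([EG92], Chapter 6, and [Fed69], 3.1.16). Near a point where $d\zeta$ has rank at least $\ell$, some $\ell$ coordinates of $\zeta$ form a submersion to $\R^\ell$. The corresponding projection of $E$ is Lebesgue null, and so is its preimage under a submersion. Hence $\nabla\gamma(a)\notin E$ for almost every small $a$.
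\end{proof}

\subsection{Proof of Theorems \ref{local} and \ref{main}}

Let $V$ be as in Theorem \ref{local}, and let $Z$ be the support of $\|V\|$. Write $m=p\dim_\R\K$ and $q=n-p$. We work near a point of $Z$, which we take as the origin.

\step{First}{choice of a projection}

Write the points of $\K^n$ as $z=(x,y)\in\K^p\times\K^q$, and let $F=\{x=0\}$. Let $G$ be $U(n)$, $Sp(n)$ or $Spin(9)$, according to $\K$. This connected group acts orthogonally on $\K^n$. It is transitive on the unit sphere, and it permutes transitively the $\K$-planes of each dimension (see [GWZ86] for $\OO^2$). Choose $g\in G$ at random for the Haar measure.

A given $\K$-plane $P$ of real dimension $m$ is almost surely transverse to $gF$. Indeed, transversality is the nonvanishing of a real analytic function of $g$, and it holds when $gF=P^\perp$. By Fubini's theorem, $gF$ is almost surely transverse to almost all tangent planes of $Z$.

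Next, choose a small sphere $S$ centred at $0$ with $\Hm^m(Z\cap S)=0$. Since $F$ has real codimension $m$ and $G$ is transitive on $S$, the probability that $gF$ meets a ball of radius $\rho$ centred on $S$ is $O(\rho^m)$. So $gF$ almost surely misses $Z\cap S$.

After a change of coordinates by an element of $G$, we may thus assume that almost all tangent planes of $Z$ are graphs of $\K$-linear maps $\K^p\to\K^q$, and that there are open balls $D\subset\K^p$ and $B\subset\K^q$, centred at $0$, with
\begin{equation}\label{box}
\overline D\times\overline B\subset\Omega,\qquad Z\cap(\overline D\times\partial B)=\emptyset .
\end{equation}
We call any product of open balls satisfying (\ref{box}) a {\it box}, whatever its centre. In a given box, the slices $Z_x=\{y\in B:(x,y)\in Z\}$, $x\in D$, are compact and lie in a fixed compact subset of $B$.

\step{Second}{second order information at almost every point}

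Say that $z=(x,y)\in Z$ is {\it good} if there is a $C^2$ map $u$ near $x$, with $u(x)=y$, such that $x$ is a point of Lebesgue density one of
\[
\{x':\ (x',u(x'))\in Z\text{ and }du(x')\text{ is }\K\text{-linear}\}.
\]
Almost every point of $Z$ is good. To see this, cover almost all of $Z$ by countably many $C^2$ submanifolds, by the theorem of Menne and Santilli. Each has the same tangent plane as $Z$ at almost all common points. By the first step it is a graph near these points, with $\K$-linear differential at them. Lebesgue's density theorem gives the assertion.

At a good point, {\it the Taylor polynomial of order two of $u$ at $x$ is regular}. Indeed, the class of $du$ modulo the $\K$-linear maps is a $C^1$ function which vanishes on a set of density one at $x$. So it vanishes at $x$ together with its first derivatives.

For $k\geq1$, the product $W=V\times\dots\times V$ is a $km$-varifold in $\Omega^k$ with support $Z^k$. It is stationary for the product metric, by Fubini's theorem. A ball of radius $\rho$ contains a product of balls of radius $\rho/\sqrt k$, so the density of $W$ is bounded below by a positive constant on $Z^k$. The set
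\[
E_k=\{(z_1,\dots,z_k)\in Z^k:\text{ some }z_i\text{ is not good}\}
\]
is $\|W\|$-null. By (\ref{dens}), it follows that $\Hm^{km}(E_k)=0$.

\step{Third}{maxima over slices are subharmonic}

Call a smooth function $\psi$ on $(\K^q)^k$ {\it admissible} if $\psi(u_1,\dots,u_k)$ is subharmonic for all regular maps $u_1,\dots,u_k$. By Lemma \ref{regular}, real linear functions are admissible, and so are the functions
\[
\psi_{k,\varepsilon}(y_1,\dots,y_k)=\sum_{i<j}\log(|y_i-y_j|^2+\varepsilon).
\]

\begin{Lem}\label{subh}
Let $D\times B$ be a box which meets $Z$, and let $\psi$ be admissible. Then no slice is empty, and the function
\[
\Psi(x)=\max\{\psi(y_1,\dots,y_k):\ y_1,\dots,y_k\in Z_x\}
\]
is subharmonic on $D$.
\end{Lem}

\begin{proof}
By compactness $\Psi$ is upper semicontinuous, and it is not identically $-\infty$. Suppose that it is not subharmonic. Then there are a closed ball $D'\subset D$ and a harmonic polynomial $h$ such that $\Psi\leq h$ on $\partial D'$ but not on $D'$. For small $\delta>0$, the function $\chi=\delta|x|^2-h$ satisfies
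\[
\Delta\chi>0,\qquad\max_{D'}(\Psi+\chi)>\max_{\partial D'}(\Psi+\chi).
\]
Let $B'\subset B$ be a closed ball whose interior contains all slices, and let $C=(D'\times B')^k$. Define
\[
f(z_1,\dots,z_k)=\psi(y_1,\dots,y_k)+\chi(x_1)-t\sum_i|x_i-x_1|^2 .
\]
Its maximum over $Z^k\cap C$ is at least $\max_{D'}(\Psi+\chi)$. At a point of $Z^k\cap\partial C$, some $x_i$ lies on $\partial D'$. By compactness,
\[
\limsup_{t\to+\infty}\ \max_{Z^k\cap\partial C}f\leq\max_{\partial D'}(\Psi+\chi).
\]
We can therefore fix $t$ so large that Lemma \ref{contact} applies to $W$, $E_k$, $C$ and $f$. It gives a vector $a$ such that $f_a$ has a local maximum on $Z^k$ at a point whose components $z_i=(x_i,y_i)$ are all good.

Let $u_i$ be the corresponding $C^2$ maps. The $C^2$ function
\[
(v_1,\dots,v_k)\longmapsto f_a\Big(\big(x_i+v_i,\,u_i(x_i+v_i)\big)_{1\leq i\leq k}\Big)
\]
is at most its value at $0$ on a set of density one at $0$. Its gradient at $0$ thus vanishes, and its Hessian there is negative semidefinite. In particular, its restriction to $v_1=\dots=v_k=v$ has Laplacian $\leq0$ at $v=0$.

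To compute this Laplacian, we may replace the $u_i$ by their Taylor polynomials of order two, which are regular. The term $\psi$ contributes a nonnegative amount, being admissible. The linear term defined by $a$ is harmonic in $v$. The term containing $t$ does not depend on $v$. Finally $\Delta\chi>0$. So the Laplacian is positive, a contradiction.

Now take $k=1$ and $\psi=0$. The subharmonic function $\Psi$ equals $-\infty$ on the open set where the slice is empty. This set must therefore be empty.
\end{proof}

\step{Fourth}{counting the sheets}

The counting argument below is the classical one for pseudoconcave sets ([Nis62]). A regularized logarithm of a determinant is also used in [Pop05] to pass from an almost everywhere Cauchy--Riemann equation to analyticity.

Return to the box of the first step. For $k\geq2$, let
\[
\Psi_k(x)=\max_{y_1,\dots,y_k\in Z_x}\ \sum_{i<j}\log|y_i-y_j|^2 .
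\]
Since slices are compact, $\Psi_k$ is the decreasing limit, as $\varepsilon\downarrow0$, of the functions attached to $\psi_{k,\varepsilon}$ by Lemma \ref{subh}. So it is subharmonic or identically $-\infty$. It equals $-\infty$ at $x$ exactly when $Z_x$ has fewer than $k$ points.

As $Z\cap(D\times B)$ has finite $\Hm^m$ measure, almost every slice is finite ([Fed69], 2.10.25). Hence some $\Psi_k$ equals $-\infty$ on a set of positive measure, and so everywhere. Thus $s=\max_{x\in D}\#Z_x$ is finite. The set
\[
\Sigma=\{x\in D:\ \#Z_x<s\}
\]
is empty if $s=1$. Otherwise it is the polar set $\{\Psi_s=-\infty\}$.

Let $x_0\in D\setminus\Sigma$. Surround the $s$ points of $Z_{x_0}$ by balls $B_1,\dots,B_s\subset B$ with disjoint closures. For a small ball $D_0$ around $x_0$, each $D_0\times B_i$ is a box. By Lemma \ref{subh}, it contains a point of $Z$ over every $x\in D_0$. By the choice of $s$, this point $(x,u_i(x))$ is unique, and
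\[
Z_x=\{u_1(x),\dots,u_s(x)\}\qquad(x\in D_0).
\]
In particular $\Sigma$ is closed. Apply Lemma \ref{subh} in $D_0\times B_i$ with $k=1$ and $\psi=\pm\lambda$, where $\lambda$ is any real linear form. Both $\lambda\circ u_i$ and $-\lambda\circ u_i$ are subharmonic, so $u_i$ is harmonic and hence smooth. Its differential is $\K$-linear almost everywhere, and then everywhere. Thus the $u_i$ are regular.

\step{Fifth}{extension across $\Sigma$, and conclusion}

A closed polar set has measure zero, does not disconnect $D$, and is removable for bounded harmonic functions ([AG01], Chapter 5).

Suppose that $\K=\C$. For $1\leq l\leq q$, form the polynomial
\[
R_l(x,w)=\prod_{i=1}^s\big(w-u_i^l(x)\big)
\]
from the $l$-th coordinates of the $u_i$. Its coefficients are well-defined bounded holomorphic functions on $D\setminus\Sigma$. They extend harmonically to $D$, and the extensions satisfy the Cauchy--Riemann equations by continuity. Let $A$ be the analytic set in $D\times B$ defined by $R_l(x,y^l)=0$ for all $l$. It has finite slices, so its dimension is at most $p$.

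Suppose that $\K=\HH$ or $\OO$. The $u_i$ are affine, and the unordered set of these $s$ affine maps is locally constant on the connected set $D\setminus\Sigma$. It is therefore constant. Let $A$ be the union of their graphs.

In both cases $A$ is closed and contains the part of $Z\cap(D\times B)$ lying over $D\setminus\Sigma$. Every good point in the box is a limit of points of this part, because $\Sigma$ has measure zero. Good points are dense in $Z$, so $Z\cap(D\times B)\subset A$.

Let $A'$ be a connected component of the set where $A$ is a smooth submanifold of real dimension $m$. Testing stationarity on fields tangent to $A'$ gives $\int_{A'}\Theta\operatorname{div}_{A'}X\,d\Hm^m=0$ for all such $X$ with compact support. So $\Theta$ is almost everywhere constant on $A'$. These components cover $A$ up to an $\Hm^m$-null set, and each is dense in an irreducible component of $A$, or in one of the affine planes. Theorem \ref{local} follows. \hfill$\Box$

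\medskip
Now let $V$ be as in Theorem \ref{main}. By Lemma \ref{trace}, Theorem \ref{local} applies in every affine chart. If $\K=\C$, the support is an analytic set of pure dimension $p$, and is algebraic by Chow's theorem. If $\K=\HH$ or $\OO$, it is covered by finitely many projective subspaces of real dimension $m$, by compactness. In either case it lies in a finite union of distinct varieties $A_j$. The smooth points of $A_j$ which lie on no other $A_i$ form a connected set of full measure in $A_j$. As above, the multiplicity of $V$ is constant on it. This proves Theorem \ref{main}. \hfill$\Box$

\begin{Rem}\label{real}
There is a stable integral $1$-varifold in $\R\PP^2$ which is not a sum of projective lines.
\end{Rem}

\begin{proof}
Take the edges of the regular icosahedral tiling of the unit sphere, modulo the antipodal map. There are $6$ vertices and $15$ edges, of length $\ell=\arctan2$. Five edges meet at each vertex at equal angles. So the net is stationary and is not a union of lines.

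If $f$ is the normal component of $X$ along an edge, with end values $a$ and $b$, then
\[
Q(X)=\sum_{\rm edges}\int_0^\ell(f'^2-f^2)\ \geq\ \sum_{\rm edges}\frac{(a^2+b^2)\cos\ell-2ab}{\sin\ell}.
\]
Equality holds for projective vector fields, since $f''+f=0$ for these. The right side is a quadratic form $Q_0$ on the $12$-dimensional space of values of $X$ at the vertices. Its trace is $30\cot\ell>0$.

Under the icosahedral rotation group, this space is induced from the standard plane representation of the dihedral group of order $10$. It splits into irreducible summands of dimensions $3$, $5$ and $4$, and $Q_0$ is scalar on each. The first summand comes from Killing fields, so $Q_0$ vanishes on it. The second comes from the projective fields $Y_l$. Formula (\ref{tracef}) also holds in $\R\PP^2$, where $\kappa=1$, so $Q_0$ vanishes on this summand too. By the value of the trace, $Q_0$ is positive on the third. Hence $Q\geq0$.
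\end{proof}

\subsection{Proof of Theorem \ref{cpn}}

This section is independent of the preceding one.

\step{First}{stability as partial closedness}

Let $V$ be a complex $2p$-varifold in $\C\PP^n$, and put $T=T_V$. For a vector field $X$ with flow $\varphi_t$, Wirtinger's inequality gives
\[
\int\Jac_P\varphi_t\,dV=\frac1{p!}\,T(\varphi_t^*\omega^p)+R(t),\qquad R(t)\geq0=R(0).
\]
If $X$ is holomorphic, then $R\equiv0$. Let $\eta=\iota_X\omega$, which is an arbitrary real $1$-form. Then $L_X\omega=d\eta$, and
\begin{align*}
L_X\omega^p&=p\,d\eta\wedge\omega^{p-1},\\
L_X^2\omega^p&=p\,d(L_X\eta)\wedge\omega^{p-1}+p(p-1)\,d\eta\wedge d\eta\wedge\omega^{p-2}.
\end{align*}
Since $R'(0)=0$, the varifold is stationary if and only if $T\wedge\omega^{p-1}$ is closed. For $p=1$ it is then stable, as $Q(X)=R''(0)\geq0$. Together with Lemma \ref{trace}, this proves part 1) for $p=1$. For $p\geq2$ and $V$ stationary, we obtain
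\begin{equation}\label{second}
Q(X)=\frac1{(p-2)!}\,T(d\eta\wedge d\eta\wedge\omega^{p-2})+Q'(X),
\end{equation}
where $Q'(X)=R''(0)$. As a difference of quadratic forms, $Q'$ is a quadratic form. It is nonnegative and vanishes on holomorphic fields.

If $T\wedge\omega^{p-2}$ is closed, then $V$ is stationary and the first term of (\ref{second}) vanishes. So $V$ is stable.

Conversely, let $V$ be stable. By Lemma \ref{trace} it is complex and $Q(Y_l)=0$. The $f_l$ span the functions $\langle Az,z\rangle/|z|^2$ with $A$ Hermitian, whose gradients are holomorphic. So $Q'(Y_l)=0$ as well. We now use, as is done for Yang--Mills fields in [BL81], that a null vector of a nonnegative form lies in its kernel. Both polar forms $Q(Y_l,\cdot)$ and $Q'(Y_l,\cdot)$ vanish, and (\ref{second}) gives
\[
T\big(d(\eta\wedge\alpha_l)\wedge\omega^{p-2}\big)=0,\qquad\alpha_l=L_{Y_l}\omega=2i\partial\bar\partial f_l,
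\]
for every $1$-form $\eta$.

The $\alpha_l$ span the real $(1,1)$-forms at each point. At the origin of an affine chart this is seen from the functions $\langle Aw,w\rangle/(1+|w|^2)$, and it follows elsewhere by unitary invariance. Hence every real $3$-form $\zeta$ of type $(2,1)+(1,2)$ can be written as $\sum\eta_l\wedge\alpha_l$, and satisfies $T(d\zeta\wedge\omega^{p-2})=0$. The same equality holds for $\zeta$ of type $(3,0)+(0,3)$, since $d\zeta$ then has no $(2,2)$ part. So $T\wedge\omega^{p-2}$ is closed, and part 1) is proved.

\step{Second}{a plurisubharmonic potential}

For a closed positive current, the potential used below is that of Lelong and Skoda [Sko72]. The new point is that partial closedness is enough to control its Levi form. Let $\beta=\frac i2\partial\bar\partial|z|^2$ on $\C^N$. Hermitian products are linear in the first variable.

\begin{Prop}\label{siu}
Let $W$ be a complex $2r$-varifold in an open set of $\C^N$, with $2\leq r<N$. Assume that $T_W\wedge\beta^{r-2}$ is closed. Then the set $\{\Theta_W\geq c\}$ is analytic for every $c>0$.
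\end{Prop}

\begin{proof}
We write $P$ also for the orthogonal projector on the plane $P$. Let $X$ be a smooth compactly supported map to $\C^N$, and let $\partial X$ be the $\C$-linear part of its differential. For every unit vector $\xi$,
\begin{align}
\int\tr(P\,\partial X)\,dW&=0,\label{one}\\
\int\Big(|P\xi|^2\tr(P\,\partial X)-\langle\partial X(P\xi),P\xi\rangle\Big)\,dW&=0.\label{two}
\end{align}
To see this, choose unitary coordinates in which $\xi$ is the first basis vector, and put $\eta=\frac i2\sum X^jd\bar z_j$. The two integrals are the values of $T_W$ on
\[
d\eta\wedge\frac{\beta^{r-1}}{(r-1)!}\qquad\text{and}\qquad d\eta\wedge\tfrac i2\,dz_1\wedge d\bar z_1\wedge\frac{\beta^{r-2}}{(r-2)!},
\]
and these vanish by hypothesis. The real part of (\ref{one}) says that $W$ is stationary. In particular $\Theta_W$ exists everywhere.

Fix a relatively compact ball $B$ in the domain, and a smooth compactly supported $\chi\geq0$ equal to $1$ near $\overline B$. For $x\in B$ and $0<\varepsilon<1$, let
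\[
U_\varepsilon(x)=-\frac1r\int\frac{\chi(z)\,d\|W\|(z)}{(|z-x|^2+\varepsilon)^r}.
\]
Fix $x$ and a unit vector $\xi$. Put $w=z-x$ and
\begin{gather*}
h=(|w|^2+\varepsilon)^{-r-1},\qquad h'=-(r+1)(|w|^2+\varepsilon)^{-r-2},\\
a=|Pw|^2,\qquad b=|P\xi|^2,\qquad\sigma=\langle w,\xi\rangle,\qquad\tau=\langle Pw,\xi\rangle .
\end{gather*}
The Levi form of $U_\varepsilon$ at $x$ in the direction $\xi$ is $\int\chi\,(h+h'|\sigma|^2)\,dW$. For $X=hw$, the integrands in (\ref{one}) and (\ref{two}) are
\[
I_1=rh+h'a,\qquad I_2=(r-1)hb+h'(ab-|\tau|^2).
\]
For $X=h\sigma\xi$, the integrand in (\ref{one}) is
\[
I_3=hb+h'\sigma\bar\tau .
\]
Apply (\ref{one}) and (\ref{two}) to $\chi X$. The terms containing derivatives of $\chi$ are supported away from $\overline B$. So the three integrals $\int\chi I_j\,dW$ are bounded independently of $x$, $\xi$ and $\varepsilon$.

The Gram determinant of $w-Pw$ and $\xi-P\xi$ is
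\[
G=(|w|^2-a)(1-b)-|\sigma-\tau|^2\geq0 .
\]
Comparing the coefficients of $h$ and of $h'$ on the two sides, we find the identity
\begin{equation}\label{key}
h+h'|\sigma|^2=-h'G+(1-b)\big((r+1)h+|w|^2h'\big)+I_2+2\operatorname{Re}I_3-I_1 .
\end{equation}
The first two terms on the right are nonnegative, because $h'<0$, $b\leq1$ and $(r+1)h+|w|^2h'=-\varepsilon h'$. Hence $U_\varepsilon+C|x|^2$ is plurisubharmonic on $B$, for a constant $C$ independent of $\varepsilon$. As $\varepsilon\downarrow0$, the functions $U_\varepsilon$ decrease to
\[
U(x)=-\frac1r\int\chi(z)\,|z-x|^{-2r}\,d\|W\|(z),
\]
which is locally integrable since $r<N$. So $U+C|x|^2$ is plurisubharmonic.

It remains to compute its Lelong number at $x\in B$. With $v_r=\pi^r/r!$, we have $\|W\|(B(x,t))=(\Theta_W(x)+o(1))\,v_rt^{2r}$ as $t\to0$. The mean of $|z-x'|^{-2r}$ over $x'\in B(x,t)$ is $O(t^{-2r})$ if $|z-x|\leq2t$. Otherwise it is $|z-x|^{-2r}(1+O(t/|z-x|))$. The mean of $U$ over $B(x,t)$ is therefore
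\[
-\frac1r\int_{|z-x|>2t}\chi(z)\,|z-x|^{-2r}\,d\|W\|(z)+O(1)=\big(2v_r\Theta_W(x)+o(1)\big)\log t .
\]
The Lelong number is thus $2v_r\Theta_W(x)$, and Siu's theorem gives the result.
\end{proof}

\step{Third}{passage to the cone}

Let $V$ be stable, and let $\pi:\C^{n+1}\setminus\{0\}\to\C\PP^n$ be the projection. Define a complex varifold $W$ of complex dimension $r=p+1$ on $\C^{n+1}\setminus\{0\}$ by
\[
\int\phi\,dW=\int\!\!\int_{\pi^{-1}(x)}\phi\big(z,d\pi_z^{-1}(P)\big)\,|z|^{2p}\,d\Hm^2(z)\,dV(x,P).
\]
The horizontal lift at $z$ of a unit vector has length $|z|$. Integration along the fibres thus shows that $T_W=\pi^*T$. We have
\[
\beta=|z|^2\pi^*\omega+\frac i{2|z|^2}\,\partial|z|^2\wedge\bar\partial|z|^2,
\]
and the last term has square zero. For $p\geq2$, the form $\beta^{p-1}$ is therefore the product of $\pi^*\omega^{p-2}$ with a smooth form. By the first step,
\[
d(T_W\wedge\beta^{r-2})=\pi^*(dT)\wedge\beta^{p-1}=0 .
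\]
For $p=1$ this holds too, since $dT=0$. So Proposition \ref{siu} applies to $W$.

We check that $\Theta_W(z)=\Theta(\pi(z))$. By homogeneity and unitary invariance we may take $z=(1,0,\dots,0)$. In the coordinates $(\lambda,w)\mapsto\lambda(1,w)/\sqrt{1+|w|^2}$, which are isometric at $(1,0)$, the measure $\|W\|$ is $|\lambda|^{2p}\,d\Hm^2(\lambda)\,d\|V\|(w)$. The equality of densities follows from
\[
\int_{|\lambda-1|<t}v_p\,(t^2-|\lambda-1|^2)^p\,d\Hm^2(\lambda)=v_{p+1}t^{2p+2}.
\]
Consequently $E_c=\{\Theta\geq c\}$ is analytic, and it is algebraic by Chow's theorem. By (\ref{dens}) it has finite $\Hm^{2p}$ measure, so its dimension is at most $p$.

\step{Fourth}{decomposition of the weight}

Let $A_j$ be the distinct $p$-dimensional irreducible components of the sets $E_{1/k}$, $k\geq1$. Put $c_j=\inf_{A_j}\Theta>0$. For each $c>c_j$, the set $E_c\cap A_j$ is a proper algebraic subset of $A_j$. So $\Theta=c_j$ almost everywhere on $A_j$. Since $\Theta$ is bounded, (\ref{dens}) shows that $\|V\|$ vanishes on $\Hm^m$-null sets. Differentiating $\|V\|$ with respect to $\Hm^m|_{A_j}$, we get $\|V\|\big|_{A_j}=c_j\Hm^m|_{A_j}$.

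Let $\mu$ be the restriction of $\|V\|$ to the complement of $\bigcup A_j$. In this complement, the set $\{\Theta>0\}$ lies in countably many varieties of dimension less than $p$, so it is $\|V\|$-null. By (\ref{dens}), a subset of $\{\Theta=0\}$ of finite $\Hm^m$ measure is also $\|V\|$-null. This proves part 2).

If $V$ is rectifiable, its weight is carried by a set of $\sigma$-finite $\Hm^m$ measure, so $\mu=0$. A rectifiable varifold is determined by its weight, and part 3) follows. \hfill$\Box$

\medskip
Our last remark shows that part 2) could not have been obtained by applying Siu's theorem for closed currents to $T_V$.

\begin{Rem}\label{notclosed}
If $3\leq p\leq n-2$, there is a stable $2p$-varifold in $\C\PP^n$ whose current $T_V$ is not closed.
\end{Rem}

\begin{proof}
In an affine chart, let $\sigma_0=\operatorname{Re}(z_1\,dz_2\wedge dz_3\wedge d\bar z_4\wedge d\bar z_5)$. The form $\sigma_0\wedge\beta^{n-4}$ is closed. Near $0$ it therefore equals $i\partial\bar\partial\gamma$ for a real form $\gamma$ of bidegree $(n-3,n-3)$, which we cut off and extend to $\C\PP^n$. By the pointwise Lefschetz isomorphism, there is a real $(2,2)$-form $\sigma$ on $\C\PP^n$ with $\sigma\wedge\omega^{n-4}=i\partial\bar\partial\gamma$. Since $\omega=\beta+O(|z|^2)$, we have $d\sigma(0)=d\sigma_0\neq0$. Put
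\[
T=\omega^{n-p}+\varepsilon\,\sigma\wedge\omega^{n-p-2}.
\]
At each point, $\omega^{n-p}$ is interior to the cone of strongly positive forms, which is generated by the duals of the complex $p$-planes. So for small $\varepsilon>0$ we have $T=T_V$ for some complex varifold $V$. The current $T\wedge\omega^{p-2}$ is closed, so $V$ is stable. But $dT=\varepsilon\,d\sigma\wedge\omega^{n-p-2}\neq0$, because multiplication by $\omega^{j}$ is injective on $5$-forms for $j\leq n-5$.
\end{proof}

\vspace{2ex}
\begin{center}{\bf References}\end{center}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{0.8ex}

[AG01] D. H. Armitage, S. J. Gardiner --- {\it Classical Potential Theory} --- Springer, 2001.

[Ale97] H. Alexander --- {\it Holomorphic chains and the support hypothesis conjecture} --- J. Amer. Math. Soc. {\bf 10} (1997), 123--138.

[All72] W. K. Allard --- {\it On the first variation of a varifold} --- Ann. of Math. {\bf 95} (1972), 417--491.

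[Ber72] M. Berger --- {\it Du c\^ot\'e de chez Pu} --- Ann. Sci. \'Ecole Norm. Sup. {\bf 5} (1972), 1--44.

[BL81] J.-P. Bourguignon, H. B. Lawson --- {\it Stability and isolation phenomena for Yang--Mills fields} --- Comm. Math. Phys. {\bf 79} (1981), 189--230.

[EG92] L. C. Evans, R. F. Gariepy --- {\it Measure Theory and Fine Properties of Functions} --- CRC Press, 1992.

[Fed69] H. Federer --- {\it Geometric Measure Theory} --- Springer, 1969.

[GWZ86] H. Gluck, F. Warner, W. Ziller --- {\it The geometry of the Hopf fibrations} --- Enseign. Math. {\bf 32} (1986), 173--198.

[HS74] R. Harvey, B. Shiffman --- {\it A characterization of holomorphic chains} --- Ann. of Math. {\bf 99} (1974), 553--587.

[HW15] R. Howard, S. W. Wei --- {\it On the existence and nonexistence of stable submanifolds and currents in positively curved manifolds and the topology of submanifolds in Euclidean spaces} --- Contemp. Math. {\bf 646} (2015).

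[Kin71] J. R. King --- {\it The currents defined by analytic varieties} --- Acta Math. {\bf 127} (1971), 185--220.

[LL10] S.-C. Lau, N. C. Leung --- {\it Conformal geometry and special holonomy} --- arXiv:1009.5040.

[LS73] H. B. Lawson, J. Simons --- {\it On stable currents and their application to global problems in real and complex geometry} --- Ann. of Math. {\bf 98} (1973), 427--450.

[Men13] U. Menne --- {\it Second order rectifiability of integral varifolds of locally bounded first variation} --- J. Geom. Anal. {\bf 23} (2013); arXiv:0808.3665.

[Nis62] T. Nishino --- {\it Sur les ensembles pseudoconcaves} --- J. Math. Kyoto Univ. {\bf 1} (1962), 225--245.

[Ohn86] Y. Ohnita --- {\it Stable minimal submanifolds in compact rank one symmetric spaces} --- T\^ohoku Math. J. {\bf 38} (1986), 199--217.

[Ope26] OpenAI --- {\it A codimension-one bound for the singular set of a stationary integral varifold} --- preprint, 2026, github.com/openai/math.

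[Pop05] D. Popovici --- {\it A simple proof of a theorem by Uhlenbeck and Yau} --- Math. Z. {\bf 250} (2005), 855--872.

[San19] M. Santilli --- {\it The spherical image of singular varieties of bounded mean curvature} --- arXiv:1903.10379.

[San21] M. Santilli --- {\it Second order rectifiability of varifolds of bounded mean curvature} --- Calc. Var. Partial Differential Equations {\bf 60} (2021); arXiv:1907.02792.

[Shi86] B. Shiffman --- {\it Complete characterization of holomorphic chains of codimension one} --- Math. Ann. {\bf 274} (1986), 233--256.

[Sim83] L. Simon --- {\it Lectures on Geometric Measure Theory} --- Australian National University, 1983.

[Siu74] Y.-T. Siu --- {\it Analyticity of sets associated to Lelong numbers and the extension of closed positive currents} --- Invent. Math. {\bf 27} (1974), 53--156.

[Sko72] H. Skoda --- {\it Sous-ensembles analytiques d'ordre fini ou infini dans $\C^n$} --- Bull. Soc. Math. France {\bf 100} (1972), 353--408.

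[Whi16] B. White --- {\it Controlling area blow-up in minimal or bounded mean curvature varieties} --- J. Differential Geom. {\bf 102} (2016), 501--535.

}

\end{document}
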